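\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{question}[prop]{Question}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\renewcommand{\theithm}{\Alph{ithm}}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\inv}{^{-1}}
\newcommand{\se}{\subseteq}
\newcommand{\fhi}{\varphi}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sP}{\mathscr{P}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Assembling the simple pieces]{Assembling the simple pieces\\ of a locally compact group}
\author{Claude}
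\date{Autonomous unpublished manuscript}

\begin{abstract}
Caprace and Monod showed that a compactly generated locally compact group without infinite discrete quotient has a canonical cocompact subgroup with finitely many non-compact simple quotients. We determine the two pieces that this leaves undescribed: the compact quotient at the top, and the failure of the simple quotients to form a direct product. Both are governed by metrisable, virtually prosoluble groups involving finitely many primes, and every possibility occurs.

We also determine the proper abstract quotients of compactly generated topologically simple groups; the finite ones are exactly the finite soluble groups. In particular, a compactly generated topologically simple group need not be abstractly simple. This settles three problems of Caprace and Monod.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

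\subsection*{On the upper structure}
Let $G$ be a compactly generated locally compact group and let $H=\Res(G)$ be its \textbf{discrete residual}, the intersection of its open normal subgroups. The main theorem of Caprace and Monod \cite[Theorems~A and~F]{CM} shows that either $G$ has an infinite discrete quotient, or $H$ is cocompact, has no non-trivial discrete quotient and has only finitely many non-compact simple quotients $S_1,\dots,S_n$. Unless they are qualified as \emph{abstract}, quotients are Hausdorff and simplicity means topological simplicity.

Two things remain to be understood. The first is the compact group $G/H$. The second is the way in which the $S_i$ fit together. Let $Q$ be the quotient of $H$ by the kernel of
$$H\longrightarrow S_1\times\cdots\times S_n.$$
In the finite or connected setting, $Q$ would be the whole product. In general it is only known to be a \textbf{quasi-product}: it has $n$ minimal non-trivial closed normal subgroups $N_1,\dots,N_n$, and their product is direct and dense (see \cite[Proposition~II.1]{CM} and \S\,\ref{sec:escape} below). We call the abstract group
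$$Q/N_1\cdots N_n$$
the \textbf{defect} of $G$. It is trivial exactly when $Q=S_1\times\cdots\times S_n$. Whether this always happens has been an open problem; see \cite[Appendix~II]{CM} and \cite[\S\,1.3]{CRW}.

The same class of groups answers both questions. Call a profinite group \textbf{tame} if it is metrisable, has an open prosoluble subgroup, and has order divisible by only finitely many primes.

\begin{ithm}\label{thm:upper}
Let $G$ be a compactly generated locally compact group and $H=\Res(G)$.
\begin{enumerate}[(i)]
\item There is a compact normal subgroup $W\lhd G$ such that $G/WH$ has a tame open normal subgroup.
\end{enumerate}
Suppose moreover that $G$ has no infinite discrete quotient. Then $G/WH$ is tame, and the following hold.
\begin{enumerate}[(i)]
\setcounter{enumi}{1}
\item Each $N_i$ is compactly generated and simple, and maps injectively onto a dense normal subgroup of $S_i$.
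\item The defect of $G$ is isomorphic to $K/B$ for some tame group $K$ and some countable dense normal subgroup $B\lhd K$.
\end{enumerate}
\end{ithm}

The subgroup $W$ cannot be omitted, since $G$ could be any profinite group. One might hope to go further and prove that the defect is always trivial, or at least Abelian. This is false. In fact there is no further restriction on either of the two pieces, nor any relation between them.

\begin{ithm}\label{thm:converse}
Let $K'$ and $K$ be tame groups, let $B$ be a countable dense normal subgroup of $K$, and let $n\geq 2$. There is a compactly generated totally disconnected locally compact group $G$, with no infinite discrete quotient and no non-trivial compact normal subgroup, such that
\begin{enumerate}[(i)]
\item $G/\Res(G)\cong K'$;
\item $\Res(G)$ has exactly $n$ non-compact simple quotients, and is a quasi-product of $n$ copies of an abstractly simple group;
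\item the defect of $G$ is isomorphic to $K/B$.
\end{enumerate}
If $K$ is trivial, the same holds for $n=1$.
\end{ithm}

A non-compact group is \textbf{just-non-compact} if all its proper quotients are compact. By \cite[Theorem~E]{CM}, such a group, if compactly generated and non-discrete, has a smallest non-trivial closed normal subgroup, its \textbf{monolith}. We obtain a statement reminiscent of Schreier's conjecture on finite simple groups, together with a converse.

\begin{icor}\label{cor:jnc}
A profinite group is the quotient of a non-discrete compactly generated totally disconnected just-non-compact group by its monolith if and only if it is tame. The monolith can always be chosen abstractly simple.
\end{icor}

\subsection*{Dense normal subgroups of simple groups}
Let $\sS$ be the class of non-discrete, compactly generated, simple, totally disconnected locally compact groups. A non-trivial defect requires a group in $\sS$ with a proper dense normal subgroup. The existence of such a group was asked in \cite[Appendix~II]{CM}, and again in \cite[Question~40]{NikSurvey} and \cite[Question~1]{CRW}. We can say exactly which quotients arise.

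\begin{ithm}\label{thm:abstract}
For an abstract group $A$, the following are equivalent.
\begin{enumerate}[(i)]
\item $A\cong S/D$ for some $S\in\sS$ and some non-trivial normal subgroup $D\lhd S$.
\item $A$ is an abstract quotient of a tame prosoluble group.
\end{enumerate}
If $A$ is finite, these conditions hold if and only if $A$ is soluble.
\end{ithm}

Thus a group in $\sS$ can map onto $\Sym(4)$, but never onto $\Sym(5)$. Recall that a locally compact group $N$ is \textbf{Ad-closed} if the map $N\to\Ad(N)$ is closed, where $\Ad(N)\leq\Aut(N)$ carries the Braconnier topology. The next statement gives a positive answer to each of the three open problems of \cite[Appendix~II]{CM}.

\begin{icor}\label{cor:problems}
For every prime $p$ there are groups $N,S\in\sS$, with $N$ abstractly simple, such that the following hold.
\begin{enumerate}[(i)]
\item $N$ embeds continuously in $S$ as a dense normal subgroup, and $S/N\cong\ZZ_p/\ZZ$.
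\item For each $n\geq2$, some compactly generated characteristically simple locally compact group is a quasi-product of $n$ copies of $N$ and has no non-trivial direct decomposition.
\item $N$ is not Ad-closed.
\end{enumerate}
\end{icor}

\subsection*{Earlier work}
Reid and Wesolek \cite{RWchief} extended the results of \cite{CM} to a finite normal series with compact, discrete or chief factors. In \cite{RWdense} they factorised dense normal embeddings through a cocompact embedding and a quotient with discrete kernel. The shape $K/B$ of the defect is essentially contained in that work; what is new in Theorem~\ref{thm:upper} is the virtual prosolubility. The finiteness of the set of primes was observed by Caprace, Reid and Willis \cite{CRW}, who also proved abstract simplicity for several subclasses of $\sS$. Nikolov \cite{Nik} showed that proper abstract quotients of $S\in\sS$ are Abelian when $S$ has a topologically finitely generated compact open subgroup. Without compact generation, simple groups with proper dense normal subgroups and non-direct quasi-products were constructed in \cite{Willis} and \cite{CM}.

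Our restrictions all come from Proposition~\ref{prop:escape}. It is inspired by the theorem of \cite{CRWcore} that dense normal subgroups contain all contraction groups, and it uses Wielandt's one-headed subnormal subgroups \cite{Wielandt} in the spirit of the Thompson--Wielandt theorem. Our examples start from the tree groups of Burger--Mozes \cite{BM} and Smith \cite{Smith}, whose simplicity rests on a theorem of Tits \cite{Tits}. We tie the local actions together by a homomorphism to $K$, and then relax the constraints in a way related to Le~Boudec's groups \cite{LB}.

\section{Basic tools}

\subsection*{Generalities}
We write $[a,b]=aba\inv b\inv$. Isomorphisms of profinite groups are topological. Tameness passes to closed subgroups, quotients and finite products. A profinite group is tame if it has a tame open subgroup, or a tame quotient with finite kernel.

We use the following standard way of defining topologies. Let $O$ be a profinite subgroup of an abstract group $M$. Suppose that conjugation by each element of $M$ restricts to a topological isomorphism between two open subgroups of $O$. Then $M$ has a unique group topology in which $O$, with its given topology, is open.

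\subsection*{Subnormal atoms}
A profinite group $H$ is an \textbf{atom} if it has an open normal subgroup $H^-$ which contains every proper closed normal subgroup, and $H/H^-$ is non-Abelian simple. Subnormal subgroups of profinite groups are understood to be closed. For finite groups the following lemma goes back to \cite{Wielandt}.

\begin{lem}\label{lem:atoms}
Let $P$ be a profinite group and $J$ a closed normal subgroup.
\begin{enumerate}[(i)]
\item If $J$ contains every subnormal atom of $P$, then $P/J$ is prosoluble.
\item If $J$ is open, then it contains all but finitely many subnormal atoms of $P$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A'\lhd A$ be open subnormal subgroups of $P$ with $A/A'$ non-Abelian simple. Say that a closed subgroup of $A$ \emph{covers} if it maps onto $A/A'$. If two covering subgroups normalise each other, then their intersection covers, because it contains their commutators and $A/A'$ is perfect. By compactness, $A$ therefore has a smallest covering normal subgroup $H_0$. Likewise $H_0$ has a smallest covering normal subgroup. The latter is normalised by $A$, so it equals $H_0$. Hence $H_0$ is an atom, with $H_0^-=H_0\cap A'$, and it is subnormal in $P$.

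If $P/J$ is not prosoluble, we can choose $A'$ containing $J$. Then $H_0\not\leq J$, which proves~(i).

Next, $H_0$ lies in every covering subnormal subgroup $H$ of $A$. Indeed, let $H=A_k\lhd\dots\lhd A_0=A$ be a chain of closed subgroups. If $H_0\leq A_i$, then $H_0\cap A_{i+1}$ covers and is normal in $H_0$, so $H_0\leq A_{i+1}$.

Now let $J$ be open and let $H\not\leq J$ be a subnormal atom. Then $H\cap J\leq H^-$, so the above applies to $A=HJ$ and $A'=H^-J$. The group $H_0$ is normal in $H$ and not contained in $H^-$, whence $H=H_0$. There are only finitely many such pairs $(A,A')$, and (ii) follows.
\end{proof}

\subsection*{Stable covers}
Let $U$ be a metrisable profinite group. A \textbf{stable cover} of $U$ is a continuous epimorphism $p\colon F\to U$, where $F$ is the free profinite group on a countable set converging to $1$, infinitely many members of which lie in $\Ker p$. Stable covers exist, since $U$ has a countable generating set converging to $1$. A stable cover followed by a continuous epimorphism is again a stable cover.

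\begin{lem}\label{lem:stable}
Let $p\colon F\to U$ be a stable cover.
\begin{enumerate}[(i)]
\item If $A\leq U$ is open, then $p\inv(A)\to A$ is a stable cover.
\item If $p'\colon F'\to U$ is a stable cover, then $p'\theta=p$ for some isomorphism $\theta\colon F\to F'$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By the Nielsen--Schreier theorem for free profinite groups \cite[\S\,3.6]{RZ}, the group $p\inv(A)$ is free on the set of non-trivial Schreier generators, which converges to $1$. This set includes all basis elements of $F$ lying in $\Ker p$.

(ii) We use Tietze transformations. Split the basis of $F$ into infinite sets $X\sqcup X_0$ with $p(X_0)=1$, and split the basis of $F'$ as $Y\sqcup Y_0$ in the same way. Let $q\colon F(X\sqcup Y)\to U$ agree with $p$ on $X$ and with $p'$ on $Y$. By symmetry, it suffices to show that $p$ is isomorphic to $q$.

Identify $X_0$ with $Y$. The map $p\colon F(X)\to U$ is surjective and open, so we can choose $\tilde y\in F(X)$, for $y\in Y$, with $p(\tilde y)=p'(y)$ and $\tilde y\to1$. The assignments $x\mapsto x$ and $y\mapsto y\tilde y$ define an automorphism of $F$, with inverse given by $y\mapsto y\tilde y\inv$. Its composite with $p$ is $q$.
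\end{proof}

\section{Restrictions on the upper structure}\label{sec:escape}

\subsection*{Escaping elements}
\begin{prop}\label{prop:escape}
Let $G$ be a compactly generated totally disconnected locally compact group and $U$ a compact open subgroup with $\bigcap_{g\in G}gUg\inv=1$. Then $U$ has a closed normal subgroup $I$ such that
\begin{enumerate}[(i)]
\item $I$ is contained in every open normal subgroup of $G$;
\item $I$ is contained in every dense normal subgroup of $G$;
\item $U/I$ is tame.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $G\neq1$. The group $G$ acts faithfully on a connected locally finite graph $\Gamma$ with vertex set $G/U$ (a Cayley--Abels graph). Let $v$ be the vertex $U$ and let $w_1,\dots,w_d$ be its neighbours. Write $U_s(w)$ for the pointwise stabiliser of the ball of radius $s$ around $w$, and put $U_s=U_s(v)$. The $U_s$ are normal in $U$ and form a basis of identity neighbourhoods. Each $U_s/U_{s+1}$ embeds in a power of $\Sym(d)$. Thus $U$ is metrisable and its order involves only primes at most $d$.

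For $h\in U_2$, let $\Gamma(h)$ be the connected component of $v$ in the subgraph spanned by the vertices $w$ with $h\in U_2(w)$. Call $h$ \textbf{escaping} if for every $s$ there is $w\in\Gamma(h)$ with $h\in U_s(w)$. The set of escaping elements is stable under inversion and under conjugation by $U$. Let $I$ be the closed subgroup that it generates.

\medskip\noindent
(i) An open normal subgroup contains some $U_s$, hence $U_s(w)$ for all $w$. It therefore contains all escaping elements.

\medskip\noindent
(ii) Let $D$ be a dense normal subgroup, and choose $g_i\in D$ with $g_iv=w_i$. For $u=(u_1,\dots,u_d)\in U_2^d$, put
$$\Pi(u)=[u_1,g_1\inv]\cdots[u_d,g_d\inv].$$
Each factor lies in $D\cap U_1$, since $g_i\inv v$ is adjacent to $v$. The image $\sP$ of $\Pi$ is a compact subset of $D$ containing $1$.

\emph{We claim that for $h\in U_2$, $w\in\Gamma(h)$ and $u\in U_2^d$, there are $\delta\in G$ and $u'\in U_2^d$ with}
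\begin{equation}\label{eq:move}
\delta v=w\qquad\text{and}\qquad h\,\Pi(u)=\delta\inv h\delta\;\Pi(u').
\end{equation}
Suppose first that $w=w_i$. Put
$$c=[u_1,g_1\inv]\cdots[u_{i-1},g_{i-1}\inv]\,u_i\in U_1,\qquad \gamma=cg_ic\inv,$$
and obtain $u'$ from $u$ by replacing $u_i$ with $u_i\,c\inv hc$. Then $\Pi(u')=h\gamma\inv h\inv\gamma\,\Pi(u)$. Hence \eqref{eq:move} holds with $\delta=\gamma h\inv$. In general we argue by induction along a path in $\Gamma(h)$. If \eqref{eq:move} holds for $w$, and $w'\in\Gamma(h)$ is adjacent to $w$, apply the first case to $\delta\inv h\delta\in U_2$ and to the neighbour $\delta\inv w'$ of $v$. This proves the claim.

If $h$ is escaping, the claim gives $h\sP\se U_s\sP$ for every $s$. Since $\sP$ is compact, we get $h\sP\se\sP$. It follows that $I\se\sP\se D$.

\medskip\noindent
(iii) Let $\sA$ be the set of subnormal atoms of $U_2$. For $H\in\sA$, let $\Gamma(H)$ be the component of $v$ in the subgraph spanned by the vertices $w$ with $H\leq U_2(w)$. If $w$ and $w'$ are adjacent, then $U_2(w)$ and $U_2(w')$ normalise each other. By induction along paths, $H$ is therefore subnormal in $U_2(w)$ for all $w\in\Gamma(H)$. Consequently, whenever $\delta v\in\Gamma(H)$, the group $H'=\delta\inv H\delta$ belongs to $\sA$, and $\Gamma(H')=\delta\inv\Gamma(H)$. Declaring $H\sim H'$ in this situation defines an equivalence relation on $\sA$.

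The action is faithful, so $\Gamma(H)\neq\Gamma$. Some $w\in\Gamma(H)$ thus has a neighbour $w'$ with $H\not\leq U_2(w')$, and then $H\not\leq U_3(w)$. This means that every equivalence class has a member not contained in $U_3$. By Lemma~\ref{lem:atoms}(ii), there are only finitely many classes. The union $\sA_0$ of the finite classes is therefore finite.

If the class of $H$ is infinite, then by Lemma~\ref{lem:atoms}(ii) it has a member inside each $U_s$. All elements of $H$ are then escaping, so $H\leq I$. Choose $s\geq2$ so large that $U_s$ contains no member of $\sA_0$. Every subnormal atom of $U_s$ lies in $\sA\setminus\sA_0$, and is hence contained in $I$. By Lemma~\ref{lem:atoms}(i), the group $U_s/(U_s\cap I)$ is prosoluble.
\end{proof}

\subsection*{The compact quotient and the defect}
\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Choose a compact open subgroup of $G/G^\circ$, and let $C\lhd G$ be the pre-image of its normal core. Then $C$ is almost connected. By the solution to Hilbert's fifth problem \cite[\S\,4.6]{MZ}, it has a largest compact normal subgroup $W$, and $C/W$ is a Lie group with finitely many components. Thus $W\lhd G$, and $WG^\circ$ has finite index in $C$. As $G^\circ\leq H$, the subgroup $WH$ has finite index in $CH$, and both are closed.

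The group $G/H$ is compactly generated and residually discrete. By \cite[Corollary~4.1]{CM}, its compact open normal subgroups form a basis of identity neighbourhoods. The same then holds for $G/WH$ and $G/CH$. In particular, $CH$ is an intersection of open normal subgroups. Applying Proposition~\ref{prop:escape} to $G/C$, we find that $I\leq CH/C$, so $G/CH$ has a tame open subgroup. Hence so does $G/WH$, and we may take it to be normal. This proves~(i).

Assume from now on that $G$ has no infinite discrete quotient. The subgroup just found has finite index, so $G/WH$ is tame.

The group $Q$ is compactly generated and has no non-trivial discrete quotient. It has no non-trivial compact or soluble normal subgroup, since no $S_i$ has one. Thus $Q^\circ$ is a product of non-compact centre-free simple Lie groups. Its outer automorphism group is finite, so $Q$ is the direct product of $Q^\circ$ and its centraliser. The simple factors of $Q^\circ$ are the connected $S_i$. They satisfy $N_i=S_i$ and do not contribute to the defect. We may therefore assume that $Q$ is totally disconnected, and also that $n\geq2$, the other cases being trivial.

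Now $Q$ is centre-free, it has no non-trivial discrete or compact quotient, and its maximal closed normal subgroups intersect trivially. Under these hypotheses, \cite[Proposition~II.1]{CM} states that $Q$ is the quasi-product of its minimal closed normal subgroups, and that taking centralisers is a bijection from these to the maximal ones. So we can number them $N_1,\dots,N_n$ in such a way that the centraliser of $N_i$ is $\Ker(Q\to S_i)$. Then $N_i$ injects into $S_i$ with dense normal image. A closed normal subgroup of $N_i$ is normalised by the dense subgroup $D=N_1\cdots N_n$, and hence by $Q$. Therefore $N_i$ is simple.

Let $U\leq Q$ be a compact open subgroup. Choose a finite set $\Sigma\se D$ which generates $Q$ together with $U$ and which has a non-trivial component in each $N_i$. Consider the subgroup of $N_i$ generated by $U\cap N_i$ and by the $U$-conjugates of the $i$th components of $\Sigma$. It is non-trivial, compactly generated, open in $N_i$, and normalised by $U$ and $\Sigma$. Hence it equals $N_i$, which proves~(ii).

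Finally, put $U'=(U\cap N_1)\cdots(U\cap N_n)$, $K=U/U'$ and $B=(U\cap D)/U'$. Then $B$ is dense and normal in $K$, and $Q/D\cong K/B$ because $Q=DU$. The group $B$ is countable, since $U\cap N_i$ has countable index in $N_i$. Proposition~\ref{prop:escape} gives $I\leq U\cap D$ with $U/I$ tame. The image of $I$ in $K$ is a countable compact group, hence finite. Thus $K$ is tame.
\end{proof}

\section{Tame groups as quotients}

The aim of this section is to realise every tame group as a quotient of a suitable permutation group. This is Proposition~\ref{prop:local}, the only result of the section that is needed later.

\subsection*{Systems of partial isomorphisms}
Let $K$ be a metrisable profinite group. A \textbf{system} over $K$ is a triple $(U,\fhi,\sT)$, where $U$ is a metrisable profinite group, $\fhi\colon U\to K$ is a continuous epimorphism, and $\sT$ is a countable family of isomorphisms $t\colon A_t\to A'_t$ between open subgroups of $U$ such that
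$$\fhi\circ t=\fhi|_{A_t}\qquad\text{and}\qquad\fhi(A_t)=K.$$
A subgroup $C\leq U$ is \textbf{invariant} if it is normalised by $\Ker\fhi$, and $C\leq A_t$ and $t(C)=C$ for all $t\in\sT$. The system is \textbf{faithful} if every invariant subgroup lies in $\Ker\fhi$, and \textbf{finite} if $\sT$ is finite. Given $m\geq2$, it is \textbf{$m$-cyclic} if for each $t$, either $A_t=A'_t=U$, or both $A_t$ and $A'_t$ are normal in $U$ with quotient $\ZZ/m$.

A system can be pulled back along a continuous homomorphism $\theta\colon K'\to K$. One replaces $U$ by $\{(u,k'):\fhi(u)=\theta(k')\}$ and lets each $t$ act on the first coordinate. This preserves being finite and being $m$-cyclic. Invariant subgroups project to invariant subgroups of $U$. Hence, if the original system is faithful, the invariant subgroups of the pull-back map into $\Ker\theta$. In particular, faithful systems restrict to faithful systems over closed subgroups of $K$.

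\begin{lem}\label{lem:HNN}
Let $(U,\fhi,\sT)$ be a finite faithful system over $K$, where $\sT$ contains the identity of $U$. There is a locally compact group $G$ containing $U$ as an open subgroup, together with an extension $\fhi\colon G\to K$, such that the following hold.
\begin{enumerate}[(i)]
\item Each $t\in\sT$ is the restriction of conjugation by an element $s_t\in\Ker\fhi$.
\item $\Ker\fhi$ is generated by $V=U\cap\Ker\fhi$ and the elements $s_t$. It acts transitively on the countable set $Y=G/U$.
\item For each open subgroup $K'\leq K$, infinitely many $y\in Y$ satisfy $\fhi(U_y)\leq K'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G_1$ be the multiple HNN-extension of $U$ with a stable letter $s_t$ for each $t\neq\mathrm{id}_U$. Topologise it so that $U$ is open, and extend $\fhi$ by $\fhi(s_t)=1$. For $u\in A_t$ we have
$$us_tu\inv=u\,t(u)\inv s_t\in Vs_t,$$
and $U=VA_t$. So the subgroup generated by $V$ and the stable letters is normal, and equals the kernel of $\fhi$ in $G_1$. This kernel is transitive on $Y_1=G_1/U$ because $\fhi(U)=K$.

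By Britton's lemma, $U\cap s_t\inv Us_t=A_t$. The normal core of $U$ in $G_1$ is therefore invariant, and so lies in $V$. By compactness, for each open $K'\leq K$ there is a non-empty finite set $Y'\se Y_1$ whose pointwise stabiliser in $U$ maps into $K'$.

Let $G=\ZZ^{(Y_1)}\rtimes G_1$, with $\ZZ^{(Y_1)}$ discrete and killed by $\fhi$. Let $s_{\mathrm{id}}$ be the basis element of $\ZZ^{(Y_1)}$ at the point $U$. Then (i) and~(ii) hold. If $\xi\in\ZZ^{(Y_1)}$ has support $Y'$ and takes distinct values on $Y'$, then the stabiliser in $U$ of the coset $\xi U$ fixes $Y'$ pointwise. There are infinitely many such $\xi$, whence~(iii).
\end{proof}

\subsection*{Finite soluble groups}
\begin{lem}\label{lem:soluble}
A finite soluble group whose prime divisors all divide $m$ admits a finite faithful $m$-cyclic system.
\end{lem}

\begin{proof}
By the Kaloujnine--Krasner theorem, such a group embeds in an iterated permutational wreath product of copies of $\ZZ/m$. The trivial group has a system as required. It therefore suffices to pass from a finite group $R$, acting transitively on a set $\Omega$, to $A\rtimes R$, where $A=(\ZZ/m)^\Omega$.

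Let $(U,\fhi,\sT)$ be a finite faithful $m$-cyclic system over $R$, containing the identity. Take $G$, $V$ and $Y$ from Lemma~\ref{lem:HNN}. Let $o\in Y$ be the point $U$, choose $y\in Y$ with $\fhi(U_y)=1$, and fix $\omega\in\Omega$. The group $G$ acts on the profinite group $W=(\ZZ/m)^Y$, and on $A$ through $\fhi$. Define an injective $U$-equivariant homomorphism $\iota\colon A\to W$ by
$$\iota(a)(uy)=a(\fhi(u)\omega)\quad(u\in U),\qquad \iota(a)=0\ \text{ outside the orbit }Uy.$$
Put $U'=(W\times A)\rtimes U$ and $\fhi'(w,a,u)=(a,\fhi(u))$. We equip $U'$ with the following maps:
\begin{itemize}
\item for each $t\in\sT$, the map $(w,a,u)\mapsto(s_tw,a,t(u))$, defined for $u\in A_t$;
\item the identity of the subgroup $\{(w,a,u):w(o)=0\}$;
\item the automorphism $(w,a,u)\mapsto(w+\iota(a),a,u)$.
\end{itemize}
This is a finite $m$-cyclic system over $A\rtimes R$. The maps of the first kind are induced by conjugation in $(W\times A)\rtimes G$.

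Let $C\leq U'$ be invariant and let $(w,a,u)\in C$. The projection of $C$ to $U$ is invariant, so $\fhi(u)=1$. Inside $(W\times A)\rtimes G$, the subgroup $C$ is normalised by $V$ and by all $s_t$. It is thus normalised by a subgroup of $G$ that is transitive on $Y$. The first coordinate of every element of $C$ vanishes at $o$, so it vanishes everywhere. Applying the last map, we obtain $\iota(a)=0$, and hence $a=0$. The system is faithful.
\end{proof}

\subsection*{Passing to the limit}
The number of maps in Lemma~\ref{lem:soluble} grows with the group, but the indices of their domains do not. This allows us to replace all the proper partial isomorphisms by a single one.

\begin{prop}\label{prop:system}
Every tame group $K$ admits a finite faithful system.
\end{prop}

\begin{proof}
Assume first that $K$ is prosoluble, and let $m\geq2$ be divisible by all the primes involved in $K$. Choose a stable cover $(\fhi,z)\colon F\to K\times\ZZ/m$ and put $F_0=\Ker z$. By Lemma~\ref{lem:stable}, both $\fhi$ and $\fhi|_{F_0}$ are stable covers of $K$, and there is an isomorphism $\tau\colon F_0\to F$ with $\fhi\tau=\fhi$.

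\medskip
\emph{We claim that $\tau$ and countably many automorphisms of $F$ form a faithful system over $K$.}

Fix an open normal subgroup $K'\lhd K$. Apply Lemma~\ref{lem:soluble} to $K/K'$ and pull back to $K$. We obtain a finite $m$-cyclic system $(U,\psi,\sT)$ over $K$ whose invariant subgroups map into $K'$. Choose a stable cover $p$ of $U$. Since $\psi p$ is a stable cover of $K$, Lemma~\ref{lem:stable}(ii) allows us to assume that $p$ is defined on $F$ and that $\psi p=\fhi$. By the same lemma, each $t\in\sT$ lifts to an isomorphism
$$\tilde t\colon p\inv(A_t)\longrightarrow p\inv(A'_t),\qquad p\,\tilde t=t\,p.$$
Note that $\fhi\,\tilde t=\fhi$. If $A_t=U$, we add the automorphism $\tilde t$ to our list.

Otherwise $A_t$ is the kernel of an epimorphism $z_t\colon U\to\ZZ/m$. As $\psi(A_t)=K$, the map $(\fhi,z_tp)\colon F\to K\times\ZZ/m$ is surjective, and so it is a stable cover. Hence some automorphism $a$ of $F$ preserves $\fhi$ and maps $p\inv(A_t)$ onto $F_0$. Similarly, some automorphism $b$ preserves $\fhi$ and maps $p\inv(A'_t)$ onto $F_0$. Then
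$$c=\tau\,b\,\tilde t\,a\inv\tau\inv$$
is an automorphism of $F$ preserving $\fhi$. We add $a$, $b$ and $c$ to the list.

Let $C\leq F$ be invariant for $\tau$ and the listed automorphisms. Then $C$ lies in the domain of each $\tilde t$, and $\tilde t(C)=C$. Thus $p(C)$ is invariant in $U$, and $\fhi(C)\leq K'$. Letting $K'$ run through the countably many open normal subgroups of $K$ proves the claim.

\medskip
Index the listed automorphisms as $(a_i)_{i\in\ZZ}$. We reduce their number by a shift argument modelled on \cite{NN}. Let
$$U=\big\{(x_i)\in F^{\ZZ}:\fhi(x_i)\text{ is independent of }i\big\},$$
with its evident map to $K$. Consider three maps: the shift, the automorphism $(x_i)\mapsto(a_i(x_i))$, and the map that applies $\tau$ to the coordinate $x_0$ alone, defined when $x_0\in F_0$. An invariant subgroup for these maps has the same projection to every coordinate. That projection is invariant for $\tau$ and for all $a_i$, so it lies in $\Ker\fhi$. This settles the prosoluble case.

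In general, let $K_0\lhd K$ be open and prosoluble, and put $R=K/K_0$. Then $K$ is a closed subgroup of $K_0^R\rtimes R$, so it suffices to treat the latter group. Given a finite faithful system $(U,\fhi,\sT)$ over $K_0$, define
$$U'=(U^R\rtimes R)\times R,\qquad\fhi'\big((u_x),r,r'\big)=\big((\fhi(u_x)),r\big).$$
Let each $t\in\sT$ act on all coordinates of $U^R$, with domain $(A_t^R\rtimes R)\times R$. Add the identity maps of the subgroups $\{r'=1\}$ and $\{r'=r\}$. An invariant subgroup lies in both of these, hence in $U^R$, and its coordinate projections are invariant in $U$. This system is therefore faithful.
\end{proof}

\subsection*{A permutation group}
\begin{prop}\label{prop:local}
Let $K$ be a tame group. There are a countably infinite set $Y$, a closed subgroup $G\leq\Sym(Y)$ with compact point stabilisers, a continuous homomorphism $\fhi\colon G\to K$, a point $o\in Y$ and an open subgroup $U\leq G_o$ with $\fhi(U)=K$, such that the following hold.
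\begin{enumerate}[(i)]
\item $G^0:=\Ker\fhi$ is transitive, compactly generated, and generated by its point stabilisers.
\item For each open subgroup $K'\leq K$, infinitely many $y\in Y$ satisfy $\fhi(U_y)\leq K'$.
\end{enumerate}
\end{prop}

\begin{proof}
Proposition~\ref{prop:system} and Lemma~\ref{lem:HNN} provide $\fhi_1\colon G_1\to K$, a compact open subgroup $U_1$, elements $s_t$, and the set $Y_1=G_1/U_1$ with base point $o_1$. By Lemma~\ref{lem:HNN}(iii), the kernel of the action on $Y_1$ lies in $\Ker\fhi_1$. Dividing it out, we may assume that the action is faithful. It remains to arrange generation by point stabilisers.

Consider the group of triples in $G_1^3$ whose entries have the same image in $K$, and form its semi-direct product with $\Sym(3)$. Let $\fhi$ denote the common image, let $U$ be the group of such triples in $U_1^3$, and put $V=U\cap\Ker\fhi$. Let $G^0$ be generated by $V$, $\Sym(3)$ and the elements $(s_t,s_t\inv,1)$. The identity
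$$(1,h\inv,h)\,(g,g\inv,1)\,(h,1,h\inv)=\big(gh,(gh)\inv,1\big)$$
shows that $G^0$ contains $(g,g\inv,1)$ for all $g\in\Ker\fhi_1$. Hence $G^0$ is normalised by the diagonal copy of $U_1$, and therefore by $U$. Put $G=G^0U$; then $G^0$ is the kernel of $\fhi$ in $G$.

Let $Y\se Y_1^3$ be the orbit of $o=(o_1,o_1,o_1)$. The stabiliser $G_o=U\rtimes\Sym(3)$ is compact and open. The set $Y$ contains all triples $(go_1,g\inv o_1,o_1)$ with $g\in\Ker\fhi_1$, as well as their permutations. This gives~(ii). It also shows that the action is faithful: an element of $G_o$ fixing all these triples preserves the position of $o_1$, so it lies in $U$, and then each of its entries acts trivially on $Y_1$. Thus $G$ is a closed subgroup of $\Sym(Y)$. Finally,
\begin{equation}\label{eq:commutator}
(g,g\inv,1)=\big[(g,1,g\inv),\,(1\,2)\big],
\end{equation}
so $G^0$ is generated by the conjugates of its point stabiliser $V\rtimes\Sym(3)$.
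\end{proof}

\section{Simple groups acting on a tree}

This section is devoted to the following construction.

\begin{thm}\label{thm:tree}
Let $K$ be a tame group and $B$ a countable normal subgroup. There are a totally disconnected locally compact group $M$, a compact open subgroup $O$, a continuous epimorphism $\kappa\colon O\to K$ and a normal subgroup $N\lhd M$ with the following properties.
\begin{enumerate}[(i)]
\item $N$ is contained in every non-trivial subgroup of $M$ that it normalises.
\item $M=NO$ and $N\cap O=\kappa\inv(B)$.
\item $V:=\Ker\kappa$ is infinite, and $N$ is generated by $V$ and finitely many further elements.
\item For each $g\in N$, we have $\kappa(gug\inv)=\kappa(u)$ for all $u$ in some open subgroup of $O$.
\end{enumerate}
\end{thm}

\subsection*{Tying the local actions together}
Take $G$, $G^0$, $U$, $Y$, $o$ and $\fhi$ from Proposition~\ref{prop:local}. Let
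$$\Delta=\{(a,b,c)\in\ZZ^3:a+b+c=0\},\qquad\Lambda=\Delta\rtimes\Sym(3).$$
The finitely generated group $\Lambda$ acts faithfully and transitively on $\Delta$. Its point stabilisers are finite, and they generate it by the computation~\eqref{eq:commutator}. Put
$$X=Y\times\Delta,\qquad x_0=(o,0),\qquad L=G\times\Lambda,\qquad L^0=G^0\times\Lambda.$$
Then $L$ is a closed subgroup of $\Sym(X)$ with compact point stabilisers. The group $L^0$ is transitive, compactly generated and generated by its point stabilisers. We regard $G$ and $\Lambda$ as subgroups of $L$. Let $\widetilde L\geq L$ be the group of all permutations of $X$ that permute the fibres $\{y\}\times\Delta$ according to an element of $G$. The homomorphism $\fhi$ extends to $\widetilde L$ through the map $\widetilde L\to G$.

Let $T$ be the tree whose edges are coloured by $X$ so that each vertex meets exactly one edge of each colour. An automorphism $g$ has a \textbf{local action} $\sigma(g,w)\in\Sym(X)$ at each vertex $w$, and
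$$\sigma(gh,w)=\sigma(g,hw)\,\sigma(h,w).$$
Any $\gamma\in\Sym(X)$ is the local action at every vertex of a unique automorphism fixing a given vertex. When $\sigma(g,w)\in\widetilde L$, we write $\kappa(g,w)=\fhi(\sigma(g,w))$.

Let $M_0$ be the group of those automorphisms $g$ that preserve the bipartition of $T$, have all local actions in $L$, and for which $\kappa(g,w)$ is \emph{independent of $w$}. The common value defines a homomorphism $\kappa\colon M_0\to K$. Its kernel $N_0$ consists of all bipartition-preserving automorphisms with local actions in $L^0$.

For the topology of pointwise convergence, $M_0$ is closed in $\Aut(T)$ and $\kappa$ is continuous. Point stabilisers in $L$ have finite orbits, so by induction on the distance, edge stabilisers in $M_0$ have finite orbits on $T$. They are therefore compact and open. The group $N_0$ is of the kind studied in \cite{Smith}; we recall the argument for the two properties that we need.

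\begin{lem}\label{lem:N0}
The group $N_0$ is generated by an edge stabiliser and finitely many further elements. It is contained in every non-trivial subgroup of $\Aut(T)$ that it normalises.
\end{lem}

\begin{proof}
Each vertex stabiliser in $N_0$ induces the transitive group $L^0$ on the adjacent edges. Hence $N_0$ is generated by two adjacent vertex stabilisers, and it preserves no end and no proper subtree. Since $L^0$ is compactly generated, the first statement follows. Since $L^0$ is generated by its point stabilisers, $N_0$ is generated by its edge stabilisers.

Being defined by local conditions, $N_0$ has Tits' independence property~(P). By \cite[Th\'eor\`eme~4.5]{Tits}, if a group with this property preserves no end and no proper subtree, then its subgroup generated by the pointwise edge stabilisers is abstractly simple or trivial. Thus $N_0$ is abstractly simple.

Let $R\leq\Aut(T)$ be normalised by $N_0$, and let $g\in R$ move a vertex $w$. Choose a neighbour $w'$ of $w$ such that neither $w'$ nor $gw'$ lies on the segment $[w,gw]$. The component $T'$ of $T\setminus\{w\}$ containing $w'$ is disjoint from $gT'$. For $a,b\in N_0$ supported on $T'$, we therefore have $[a,b]=[[a,g],b]\in R$. We can choose $a$ and $b$ not to commute, as the point stabilisers of $L^0$ contain copies of $\Sym(3)$. So $R\cap N_0\neq1$, and hence $N_0\leq R$.
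\end{proof}

Fix an edge $\{v,v'\}$ of colour $x_0$. Let $j$ be the colour-preserving involution that exchanges $v$ and $v'$. It normalises $M_0$ and preserves $\kappa$. Define compact open subgroups of $M_0$ by
$$P=\{g\in M_0: gv=v,\ \sigma(g,v)\in U\},\qquad O=P\cap jPj.$$
The automorphisms fixing $v$ with constant local action in $U$ lie in $O$. Hence $\kappa(O)=K$ and $M_0=N_0O$. The group $V=O\cap N_0$ has finite index in an edge stabiliser of $N_0$. It is infinite, since every half-tree supports a non-trivial element of $N_0$.

\subsection*{Two further automorphisms}
We now enlarge $N_0$ so that it acquires all the elements of $\kappa\inv(B)$. The group $B$ need not be finitely generated, so we encode all its elements in a single automorphism $f$. A second automorphism $r$ will extract them one at a time.

For $x\in X$, let $T_x$ be the component of $T\setminus\{v\}$ attached by the edge of colour $x$. Choose $n_x\in N_0$ fixing $v$ with $n_xT_{x_0}=T_x$, taking $n_{x_0}=1$. An automorphism $g$ fixing $v$ then has coordinates $(g_x;\gamma)$. Here $\gamma=\sigma(g,v)$, and $g_x$ is the automorphism that agrees with $n_{\gamma x}\inv\,g\,n_x$ on $T_{x_0}$ and is trivial elsewhere. These coordinates can be prescribed arbitrarily, and
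$$(g_x;\gamma)\,(g'_x;\gamma')=(g_{\gamma'x}\,g'_x;\gamma\gamma').$$
We write $\hat\gamma=(1;\gamma)$.

Let $E$ be the group of automorphisms $e$ supported on $T_{x_0}$ whose local actions at the vertices of $T_{x_0}$ lie in $L$ and have a common image under $\fhi$. Denote that image by $\kappa(e)$. The homomorphism $\kappa\colon E\to K$ is surjective. Since the local actions of the $n_x$ lie in $L^0$, we have
\begin{equation}\label{eq:M0}
(g_x;\gamma)\in M_0\iff\gamma\in L,\ \text{ and }\ g_x\in E\ \text{ with }\ \kappa(g_x)=\fhi(\gamma)\ \text{ for all }x.
\end{equation}
In particular, $\hat\gamma\in N_0$ for all $\gamma\in L^0$.

Each $b\in B$ has a countable conjugacy class in the compact group $K$, and hence an open centraliser. The $U$-orbits in $Y$ are finite. By Proposition~\ref{prop:local}(ii), we can thus choose points $y_b\in Y$, in pairwise distinct $U$-orbits, such that $\fhi(U_{y_b})$ centralises $b$. Define $\beta\colon Y\to B$ by $\beta(uy_b)=\fhi(u)\,b\,\fhi(u)\inv$ for $u\in U$, and by $\beta=1$ off these orbits. Then
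\begin{equation}\label{eq:beta}
\beta(uy)=\fhi(u)\,\beta(y)\,\fhi(u)\inv\qquad(u\in U,\ y\in Y).
\end{equation}
For each $y\in Y$, choose $e_y\in E$ with $\kappa(e_y)=\beta(y)$.

The group $\Sym(3)$ has infinitely many orbits of size three in $\Delta$, namely those of the points $(-2a,a,a)$ with $a\neq0$. So there are distinct points $z_{i,k}\in\Delta$, for $i\in\ZZ$ and $k\in\{1,2,3\}$, such that $\pi z_{i,k}=z_{i,\pi(k)}$ for all $\pi\in\Sym(3)$. Define $f=(f_x;1)$ by
$$f_{(y,z_{i,1})}=e_y,\qquad f_{(y,z_{i,2})}=e_y\inv\qquad(y\in Y,\ i\geq0),$$
with all other coordinates trivial. Define $r=\hat\rho$, where $\rho\in\widetilde L$ is given by
$$(o,z_{i,1})\mapsto(o,z_{i+1,1}),\qquad(o,z_{i,3})\mapsto(o,z_{i-1,3})\qquad(i\in\ZZ)$$
and fixes all other points.

\begin{lem}\label{lem:normalise}
Conjugation by $f$ and by $r$ preserves both $P$ and $\kappa|_P$.
\end{lem}

\begin{proof}
Let $g=(g_x;u)\in P$. Then $fgf\inv=(f_{ux}\,g_x\,f_x\inv;u)$. By \eqref{eq:beta}, we have $\kappa(f_{ux})=\fhi(u)\,\kappa(f_x)\,\fhi(u)\inv$, and so $\kappa(f_{ux}\,g_x\,f_x\inv)=\fhi(u)$. Since $U$ fixes $o$, it commutes with $\rho$, which gives $rgr\inv=(g_{\rho\inv x};u)$. In both cases we conclude by \eqref{eq:M0}. The same computations apply to $f\inv$ and $r\inv$.
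\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Set
$$N=\langle N_0,\ f,\ r,\ jfj,\ jrj\rangle,\qquad M=\langle N,O\rangle.$$
The involution $j$ normalises $N$. Property~(iii) follows from Lemma~\ref{lem:N0}.

Let $s$ be one of the four additional generators and let $u\in O$. By Lemma~\ref{lem:normalise}, the element $s\inv usu\inv$ lies in $M_0$ and is killed by $\kappa$. Thus $usu\inv\in sN_0$. It follows that $O$ normalises $N$ and that $M=NO$. Moreover, each generator of $N$ conjugates an open subgroup of $O$ onto another, continuously and preserving $\kappa$. Hence so does every element of $N$. This provides the topology of $M$ and proves~(iv).

\medskip
\emph{We claim that the normal closure of $N_0$ in $N$ is $N$.}

Conjugation by $\widehat{(1\,2)}\in N_0$ inverts $f$. The product of the three conjugates of $f$ by the powers of $\widehat{(1\,2\,3)}\in N_0$ is trivial. So the image of $f$ modulo the normal closure satisfies $f^2=f^3=1$, and is trivial. The same argument applies to $r$, using $(1\,3)$ in place of $(1\,2)$. Conjugating by $j$ takes care of the other two generators, and the claim follows. Together with Lemma~\ref{lem:N0}, it proves~(i).

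\medskip
\emph{We claim that $\kappa(N\cap M_0)=B$.}

The automorphisms $g$ with local actions in $\widetilde L$ and with $\kappa(g,w)\in B$ for all $w$ form a group. It contains all the generators of $N$, so $\kappa(N\cap M_0)\leq B$.

Conversely, let $b\in B$ and put $e=e_{y_b}$. Choose $\gamma\in G^0$ with $\gamma y_b=o$, and let
$$h=\hat\gamma f\hat\gamma\inv=(h_x;1)\in N.$$
The coordinate of $h$ at $(o,z_{i,1})$ is $e$ for $i\geq0$ and is trivial for $i<0$. Its coordinates at the points $(o,z_{i,3})$ are trivial. Hence
$$[h,r]=\big(h_x\,h_{\rho\inv x}\inv;1\big)$$
has coordinate $e$ at $(o,z_{0,1})$ and trivial coordinates elsewhere. Conjugating by $\hat\delta$, where $\delta\in L^0$ maps $(o,z_{0,1})$ to $x_0$, we find that $e\in N$. Then $jej\in N$ as well. These two elements are supported on the complementary half-trees determined by $\{v,v'\}$. Their product has, at every vertex, a local action in $L$ with image $b$. It therefore lies in $N\cap M_0$ and is mapped to $b$ by $\kappa$. This proves the claim.

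Since $N$ contains the kernel $N_0$ of $\kappa\colon M_0\to K$, we conclude that $N\cap O=\kappa\inv(B)$. This completes the proof of~(ii).
\end{proof}

\section{Quasi-products and abstract quotients}

\subsection*{Fibre products}
Keep the notation of Theorem~\ref{thm:tree}. By~(i), the group $N$ is abstractly simple, and its centraliser in $M$ is trivial. Being infinite and simple, it is not contained in any profinite group. By (iii) and~(iv), it carries a locally compact group topology in which $V$ is compact and open. With this topology, $N$ belongs to $\sS$ and its inclusion in $M$ is continuous.

Let $S$ be the closure of $N$ in $M$. By~(ii), we have $S=N\,\kappa\inv(\overline B)$, so $S$ is compactly generated. By~(i), it is simple. Thus
\begin{equation}\label{eq:S}
S\in\sS\qquad\text{and}\qquad S/N\cong\overline B/B.
\end{equation}
To obtain quasi-products we take fibre products. This is a variant of the scheme proposed in \cite[Appendix~II]{CM}.

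\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Apply Theorem~\ref{thm:tree} to the tame group $K'\times K$ and its normal subgroup $1\times B$. Define
\begin{align*}
G&=\{(m_1,\dots,m_n)\in M^n: m_1N=\dots=m_nN\},\\
O_n&=\{(u_1,\dots,u_n)\in O^n:\kappa(u_1)=\dots=\kappa(u_n)\},
\end{align*}
and write $\kappa\colon O_n\to K'\times K$ for the common value. Then $G=N^nO_n$. By Theorem~\ref{thm:tree}(iv), there is a group topology on $G$ in which $O_n$ is compact and open. The group $G$ is compactly generated, and the projections $G\to M$ are continuous, open and surjective.

Let $N_i$ be the $i$th factor of $N^n$. For $n\geq2$ it is closed, being the intersection of the kernels of the other projections. For $n=1$ and $K=1$ it is closed because $N\cap O=V$. In both cases $N_i\cap O_n\cong V$, so $N_i$ is topologically isomorphic to $N$.

Let $H$ be the closure of $N^n$. Since $N^n\cap O_n=\kappa\inv(1\times B)$ and $\kappa$ is open, we have $H=N^n\,\kappa\inv(1\times K)$. Hence
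$$G/H\cong K'\qquad\text{and}\qquad H/N^n\cong K/B.$$

Let $R\leq G$ be normalised by $N^n$, and suppose that its $i$th projection is non-trivial. Then $1\neq[R,N_i]\leq R\cap N_i$, so $N_i\leq R$. It follows that $G$ has no non-trivial compact normal subgroup. It also follows that every open normal subgroup contains $H$. As $G/H$ is profinite, we get $H=\Res(G)$, and $G$ has no infinite discrete quotient.

Now let $R$ be a closed normal subgroup of $H$, and let $J$ be the set of indices at which its projection is non-trivial. If $J=\{1,\dots,n\}$, then $R=H$. Otherwise each element of $R$ has a trivial entry, so all its entries lie in $N$, and $R=\prod_{i\in J}N_i$. The simple quotients of $H$ are therefore given by the $n$ projections $H\to S$, and its minimal closed normal subgroups are the $N_i$. In the notation of the introduction, $Q=H$ and the defect is $H/N^n\cong K/B$.
\end{proof}

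\begin{proof}[Proof of Corollary~\ref{cor:jnc}]
Let $G$ be a group as in the statement, with monolith $L$. Its open normal subgroups are non-trivial, so they contain $L$ and have finite index. Since $G/L$ is profinite, $L=\Res(G)$. As $G$ has no non-trivial compact normal subgroup, Theorem~\ref{thm:upper} shows that $G/L$ is tame.

Conversely, apply Theorem~\ref{thm:tree} to a tame group $K$ with $B=1$. Then $N$ is closed, $M/N\cong K$, and $M$ is just-non-compact with monolith $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:problems}]
Take $K'=1$, $K=\ZZ_p$ and $B=\ZZ$ in the proof of Theorem~\ref{thm:converse}. Assertion~(i) is \eqref{eq:S}.

The proper closed normal subgroups of $H$ are the groups $\prod_{i\in J}N_i$ with $J\subsetneq\{1,\dots,n\}$. Since $\Sym(n)$ acts on $H$ by permuting the entries, $H$ is characteristically simple. Both factors of a non-trivial direct decomposition would be contained in $N^n$, whereas $H\neq N^n$. This proves~(ii).

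For~(iii), choose $u_k\in O$ with $\kappa(u_k)=p^k$ and $u_k\to1$ in $O$. The $u_k$ belong to $N$ and lie in distinct non-trivial cosets of $V$. They thus form a closed subset of $N$ that does not contain $1$. On the other hand, for $n=2$ we have $(u_k,u_k)\to1$ in $H$. The conjugation action of $H$ on its closed normal subgroup $N_1\cong N$ is continuous, so $\Ad(u_k)\to1$ in $\Aut(N)$. As $\Ad$ is injective on $N$, it is not a closed map.
\end{proof}

\subsection*{Abstract quotients}
\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
(i) $\Rightarrow$ (ii) Let $U$ be a compact open subgroup of $S$. Its normal core is trivial and $D$ is dense. By Proposition~\ref{prop:escape}, there is a closed normal subgroup $I\lhd U$ with $I\leq D$ and $U/I$ tame. Let $U'/I$ be an open prosoluble subgroup of $U/I$. Then $S=DU'$, so $S/D$ is an abstract quotient of $U'/I$.

\medskip\noindent
(ii) $\Rightarrow$ (i) Let $P$ be tame and prosoluble, and let $P_1\geq P_2\geq\cdots$ be open normal subgroups with trivial intersection. Put
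$$K=\prod_k P/P_k,\qquad B=\bigoplus_k P/P_k.$$
Then $K$ is tame, and $B$ is a countable dense normal subgroup. Fix a non-principal ultrafilter on the index set. For $(x_k)\in K$ and each $l$, the images of the $x_k$ in the finite group $P/P_l$ have a limit along the ultrafilter. These limits are compatible, and define an abstract epimorphism $K\to P$ that kills $B$. By \eqref{eq:S}, there are $S\in\sS$ and $1\neq N\lhd S$ with $S/N\cong K/B$. So $S/N$ maps onto $P$, and hence onto every abstract quotient of $P$.

\medskip
Finite soluble groups satisfy~(ii). Conversely, let $A$ be a finite abstract quotient of a prosoluble group $P$, and let $p$ be a prime. The group $P$ is the product of a Sylow pro-$p$ subgroup and a Hall $p'$-subgroup \cite[\S\,2.3]{RZ}. In a pro-$\pi$ group, every element is a $q$th power for each prime $q\notin\pi$, so its finite abstract quotients are $\pi$-groups. Hence $A$ is the product of a $p$-group and a $p'$-group. Thus $A$ has a $p$-complement for every $p$, and it is soluble by Hall's theorem \cite{Hall}.
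\end{proof}

\subsection*{Open problems}
Our construction does not decide whether abstract simplicity is restored by stronger finiteness conditions. In the first question below, all proper abstract quotients are Abelian by \cite{Nik}.

\begin{question}
Is a group in $\sS$ abstractly simple if its compact open subgroups are topologically finitely generated?
\end{question}

\begin{question}
Is a group in $\sS$ abstractly simple if all its open subgroups are compactly generated?
\end{question}

\end{document}
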